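# Edgeworth Expansions and Bootstrap Refinements for Autoregressions without Cramér's Condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** The higher-order theory of time series inference rests on Cramér-type smoothness conditions, which exclude lattice shocks. This paper shows that such conditions are unnecessary for a large class of statistics. We study smooth functions of polynomial sample moments of a stable VARMA process whose influence function couples shocks at arbitrarily distant dates. First, we prove that these statistics have Edgeworth expansions of every order, uniformly over shock distributions that are restricted only through their moments. Then, we show that the coupling requirement cannot be dropped. Finally, we prove that residual bootstrap intervals in VAR models have coverage error $O(n^{-1})$ when one-sided and $O(n^{-2})$ when symmetric, even if the shocks take only two values.

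KEYWORDS: Edgeworth Expansion, Cramér's Condition, Residual Bootstrap, Lattice Distributions, Vector Autoregression.

## 1 Introduction

This paper adds to the higher-order theory of inference for time series. That theory justifies the bootstrap through Edgeworth expansions, and its general results require the data to be smooth. Götze and Hipp (1983) impose a conditional version of Cramér's condition, and Götze and Hipp (1994) verify it for shocks with a density. Conditions of this type underlie the results of Bose (1988) and Prášková (1995) for autoregressions, Hall and Horowitz (1996) and Andrews (2002) for GMM, and Lahiri (2010) for studentized statistics. For independent data, some such condition is unavoidable: with lattice observations both the expansion and the bootstrap refinement fail (Esseen, 1945; Singh, 1981). Whether autoregressive estimators need one has, as far as we know, remained open, even for least squares in an AR(1) model with Poisson shocks.

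We show that serial dependence can supply all the smoothness that is needed. The relevant property belongs to the statistic. We say that it has *infinite range* if its influence function contains interactions between shocks at arbitrarily long lags. Least squares in an AR(1) model has this property whenever $\rho\ne0$.

Our first result, Theorem 4.1, gives Edgeworth expansions of every order for statistics with infinite range. It imposes no density, non-lattice or Diophantine condition. It is also uniform over the shock distributions that obey given moment bounds and a nondegeneracy bound expressed in moments, so it applies directly to the empirical distribution of the residuals. Corollary 4.1 covers least squares in ARMA models. Proposition 4.1 shows that, without infinite range, even the one-term expansion can fail.

Our second result, Theorem 5.1, concerns the residual bootstrap for smooth functions of VAR parameters, such as impulse responses. One-sided and symmetric percentile-$t$ intervals have coverage errors $O(n^{-1})$ and $O(n^{-2})$. These are the rates known for independent data *under* Cramér's condition (Hall, 1988). For comparison, Bose (1988) obtains a bootstrap approximation error of $o(n^{-1/2})$ and assumes Cramér's condition for the shock and its square.

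Several papers weaken Cramér's condition in other ways. The closest are Jirak, Wu and Zhao (2021) and Jirak (2021), who obtain one-term expansions for sums of dependent variables under non-lattice type conditions, and Fernando and Liverani (2021), who derive expansions of any order for sums from an assumed high-frequency bound on a transfer operator. For independent data, Angst and Poly (2017) and Song (2018) use a weak Cramér condition that still excludes lattices. Bai and Rao (1991) and Wei, Hu and Bai (2025) require smoothness of only some coordinates. Karabulut and Lahiri (1997) obtain a refinement with lattice errors in a regression whose design provides the smoothing.

Our proofs use the symmetrization of Götze (1979), the factorization of Heinrich (1982), and a variant of the outlier removal of Dunagan and Vempala (2004). The interaction that we study is an analogue of the temporal distance function in Dolgopyat (1998). The main new step shows that its second moment obeys a linear recurrence and therefore passes through every scale.

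Section 2 gives the setup and Section 3 defines the range of a statistic. Sections 4 and 5 present the expansions and the bootstrap results, and Section 6 concludes. The proofs are in Appendices A and B.

## 2 Setup and Previous Results

Consider the model
$$X_t=AX_{t-1}+Bu_t,\qquad t\ge1,\tag{1}$$
where $X_t\in\mathbf R^d$, the shocks $u_t\in\mathbf R^k$ are i.i.d. with distribution $P$, and $X_0$ is independent of $\{u_t:t\ge1\}$. The matrix $A$ is stable, meaning that its eigenvalues lie inside the unit circle. Every causal VARMA process, stacked with finitely many lags, can be written this way. The shocks need not have mean zero, so intercepts are allowed. We extend them to a two-sided i.i.d. sequence and write $Z_t=\sum_{i\ge0}A^iBu_{t-i}$ for the stationary solution.

Let $g:\mathbf R^d\to\mathbf R^q$ list all monomials of degree between $1$ and $D$. Put $\bar g_n=n^{-1}\sum_{t=1}^ng(X_t)$, $\mu=Eg(Z_0)$ and $S_n=\sqrt n(\bar g_n-\mu)$. For a smooth real function $H$, we study
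$$T_n=\sqrt n\,\{H(\bar g_n)-H(\mu)\}.$$
This class contains sample autocorrelations, least squares and instrumental variables estimators, and their classical and heteroskedasticity-robust $t$-statistics. Let $\ell=\nabla H(\mu)$, so that $\ell^\top(g-\mu)$ is the influence function. Let $\Sigma=\lim_n\operatorname{Var}(S_n)$, which may be singular, and let $\sigma^2=\ell^\top\Sigma\ell$.

### 2.1 Previous Results

An Edgeworth expansion of order $s$ approximates the distribution function of $T_n$ by
$$\Psi_{n,s}(x)=\Phi(x/\sigma)+\sum_{j=1}^sn^{-j/2}p_j(x)\phi(x/\sigma),\tag{2}$$
where the $p_j$ are polynomials and $\Phi,\phi$ are the standard normal distribution function and density. The usual route first expands the distribution of the vector $S_n$, as in Götze and Hipp (1983), and then transforms the result, as in Bhattacharya and Ghosh (1978).

That route is closed when the shocks are lattice. If $y_t=\rho y_{t-1}+u_t$ with Poisson shocks, then $u_t^2$ is an integer-valued linear combination of $y_t^2$, $y_ty_{t-1}$ and $y_{t-1}^2$. The vector of second sample moments therefore has a lattice direction and has no expansion. We instead expand the scalar $T_n$, using only directions close to $\ell$.

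## 3 The Range of a Statistic

Let $\{\tilde u_t\}$ be an independent copy of $\{u_t\}$. For a function $F$ of the shocks, let $\Delta_sF$ be $F$ minus its value when $u_s$ is replaced by $\tilde u_s$. For $a\in\mathbf R^q$ and $j\ge1$, define the interaction at lag $j$ and its second moment by
$$W_j(a)=\sum_{t\ge0}\Delta_0\Delta_{-j}\,a^\top g(Z_t),\qquad v_j(a)=E\,W_j(a)^2 .$$
We say that $T_n$ has **infinite range** if $v_j(\ell)>0$ for infinitely many $j$. This is a finite condition. Put
$$N=\binom{d^2+2D}{2D},\qquad \nu(a)=\Big(\sum_{j=N+1}^{2N}v_j(a)\Big)^{1/2}.$$
Then $\nu$ is a seminorm, and Lemma B.1 shows that infinite range is equivalent to $\nu(\ell)>0$.

For example, suppose that the shocks are scalar and the influence function is $u_t\sum_{j\ge1}b_ju_{t-j}$. Then
$$W_j(\ell)=b_j(u_0-\tilde u_0)(u_{-j}-\tilde u_{-j}),$$
so the range is infinite exactly when infinitely many $b_j$ are nonzero. For least squares in the AR(1) model, $b_j$ is proportional to $\rho^{j-1}$.

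The example explains why lattices do no harm. A large frequency $\tau$ may resonate with the interactions at short lags. However, there is a lag of order $\log\tau$ at which $\tau b_j$ is small enough to rule out resonance and large enough to cause cancellation. We now make this precise. Fix $C_0\ge1$, $\varrho\in(0,1)$ and an integer $r$.

**Assumption 3.1.** $\|A^j\|\le C_0\varrho^j$ for all $j\ge0$, $\|B\|\le C_0$, and $E|u_1|^r+E|X_0|^r\le C_0$.

**Proposition 3.1.** *Suppose Assumption 3.1 holds with $r\ge4D$. Fix $K,c_1>0$ and let $m=\lceil\log^2n\rceil$. There are positive constants $c,C,n_0$, common to all such models, for which*
$$\Big|E\exp\Big(i\sum_{t=1}^na^\top g(X_t)\Big)\Big|\le\exp\Big(-\frac{cn}{m}\min\{|a|^2,m^{-3D-1}\}\Big)+Cn|a|\varrho^m$$
*whenever $n\ge n_0$, $n^{-1/2}\le|a|\le n^K$ and $\nu(a)\ge c_1|a|$.*

This bound replaces Cramér's condition. Its proof, in Appendix A.1, has three ideas. Symmetrization reduces the problem to a lower bound on $E[1-\cos W_j(a)]$ at a single lag. The sequence $v_j(a)$ solves a linear recurrence, so it visits every scale on its way to zero. Finally, after a small part of $P$ is removed, the second moment of $W_j(a)$ controls its maximum up to a power of $\log n$.

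## 4 Uniform Edgeworth Expansions

The next assumption concerns the statistic. Fix $c_0>0$.

**Assumption 4.1.**

(i) On the ball of radius $c_0$ around $\mu$, the function $H$ is $r$ times continuously differentiable, with partial derivatives of orders $1,\dots,r$ bounded by $C_0$. It is measurable elsewhere.

(ii) $\sigma\ge c_0$ and $\nu(\ell)\ge c_0$.

Part (i) is the usual smooth function model. For a single model, part (ii) says that the asymptotic variance is positive and the range is infinite. It involves $P$ only through its moments up to order $2D$.

Let $\vartheta$ collect $A$, $B$, the moments of $u_1$ and $X_0$ up to order $r$, and the derivatives of $H$ at $\mu$ of orders $1,\dots,r$.

**Theorem 4.1.** *For every $s\ge1$ there is an $r$, depending only on $(s,d,k,D)$, with the following property. There is a constant $C$ such that every model satisfying Assumptions 3.1 and 4.1 obeys*
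$$\sup_{x\in\mathbf R}\big|\Pr(T_n\le x)-\Psi_{n,s}(x)\big|\le Cn^{-(s+1)/2}\qquad\text{for all }n.$$
*The polynomials satisfy $p_j(-x)=(-1)^{j+1}p_j(x)$. Their coefficients and $\sigma$ are $C^\infty$ functions of $\vartheta$ on the set where $A$ is stable and $\sigma>0$.*

The same constant $C$ serves for Gaussian, Poisson and two-point shocks. No such statement holds for a mean of independent observations, because a moment class contains lattice distributions.

The proof is in Appendix A.2. Low frequencies are handled by cumulants. At high frequencies, we write $e^{itT_n}$ as a superposition of functions $e^{i(t\ell+\xi)^\top S_n}$ with $|\xi|$ much smaller than $|t|$, and apply Proposition 3.1 to each of them.

The theorem also covers estimators that are only approximately functions of sample moments.

**Corollary 4.1.** *Let $\mathsf a(L)y_t=\mathsf b(L)e_t$, with $y_t=e_t=0$ for $t\le0$. Suppose that $\mathsf a$ and $\mathsf b$ are coprime, have exact degrees $p$ and $p'$, equal one at zero, and have no zeros in the closed unit disk. Suppose that the $e_t$ are i.i.d. with mean zero, positive variance and finite moments of all orders. Let $\theta_0$ be the vector of the $p+p'$ coefficients. Let $\hat\theta$ minimize the sum of squared residuals over a sufficiently small fixed closed ball around $\theta_0$. Then, for every $\lambda\ne0$ and every $s$, the distribution function of $\sqrt n\,\lambda^\top(\hat\theta-\theta_0)$ has an expansion (2) with uniform error $O(n^{-(s+1)/2})$.*

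The next result shows what can happen when the range is finite.

**Proposition 4.1.** *Consider a model that satisfies Assumptions 3.1 and 4.1(i) for every $r$, with constants that may depend on $r$, and that has $\sigma>0$. Suppose there is $h>0$ such that, for each $n$, the sum $\sum_{t=1}^n\ell^\top g(X_t)$ takes values in a translate of $h\mathbf Z$. Then, for every choice of the polynomial $p_1$,*
$$\liminf_{n\to\infty}\sqrt n\,\sup_x|\Pr(T_n\le x)-\Psi_{n,1}(x)|>0 .$$

**Remark 4.1.** Let $y_t=\rho y_{t-1}+u_t$ with $|\rho|<1$ and zero initial values. If $\rho\ne0$, the least squares $t$-statistic has expansions of every order for all centered, nondegenerate shock distributions with finite moments. If $\rho=0$ and the shocks are equally likely signs, its influence function is $u_tu_{t-1}$ and Proposition 4.1 applies. The range condition is therefore exact for this model.

**Remark 4.2.** In the same model, consider the coefficient on $y_{t-1}$ in the regression of $y_t$ on $(y_{t-1},y_{t-2})$. This is the lag-augmented local projection of Montiel Olea and Plagborg-Møller (2021) at horizon one. With sign shocks, its influence function is $u_tu_{t-1}$ for every $\rho$. Thus adding one redundant lag can destroy the expansion.

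## 5 Asymptotic Refinements

Consider the $k$-dimensional VAR($p$) model
$$y_t=c+\Theta x_{t-1}+e_t,\qquad x_t=(y_t^\top,\dots,y_{t-p+1}^\top)^\top,\qquad t=1,\dots,n,$$
with $x_0$ fixed and observed. Let $\Omega=\operatorname{Var}(e_t)$ and let $F$ be the companion matrix. The parameter of interest is $\theta=f(\Theta,\Omega)$, where $f$ is $C^\infty$ near the true value. Reduced-form and recursively identified impulse responses are examples.

Let $\bar x$ and $\Gamma$ be the stationary mean and variance of $x_t$. The least squares plug-in estimator $\hat\theta$ has influence function
$$\psi_t=e_t^\top\Lambda(x_{t-1}-\bar x)+e_t^\top\Xi e_t-\operatorname{tr}(\Xi\Omega),\qquad \Lambda=\frac{\partial f}{\partial\Theta}\Gamma^{-1},\quad\Xi=\frac{\partial f}{\partial\Omega}.\tag{3}$$
We estimate $\tau^2=E\psi_t^2$ by $\hat\tau^2=n^{-1}\sum_t\hat\psi_t^2$, where hats denote sample analogues with divisor $n$. If $f$ does not depend on $\Omega$, the classical choice $\hat\tau^2=\operatorname{tr}(\hat\Omega\hat\Lambda\hat\Gamma\hat\Lambda^\top)$ is also allowed. The root is $R_n=\sqrt n(\hat\theta-\theta)/\hat\tau$. Roots are set to zero when they are undefined.

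### 5.1 Bootstrap Critical Values

**Step 1:** Estimate $(c,\Theta)$ by least squares and keep the residuals.

**Step 2:** Starting from $x_0$, simulate the fitted model with shocks drawn independently from the residuals.

**Step 3:** Compute $R_n^*=\sqrt n(\hat\theta^*-\hat\theta)/\hat\tau^*$ from the simulated sample.

**Step 4:** Let $c_1^*$ and $c_2^*$ be the $1-\alpha$ quantiles of $R_n^*$ and $|R_n^*|$ under the bootstrap distribution $\Pr^*$.

The resulting intervals are $[\hat\theta-c_1^*\hat\tau/\sqrt n,\infty)$ and $\hat\theta\pm c_2^*\hat\tau/\sqrt n$.

### 5.2 Formal Conditions and Results

**Assumption 5.1.**

(i) The $e_t$ are i.i.d. with mean zero, nonsingular variance and finite moments of all orders.

(ii) $F$ is stable and $\Lambda F^{kp}\ne0$.

Part (i) allows any lattice. Part (ii) yields infinite range. If the coefficient matrix on lag $p$ is nonsingular, then $F$ is invertible and the condition on $\Lambda$ reduces to $\partial f/\partial\Theta\ne0$.

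**Theorem 5.1.** *Suppose Assumption 5.1 holds and fix $\alpha\in(0,1)$. Then*

*(a) $E\sup_x|\Pr^*(R_n^*\le x)-\Pr(R_n\le x)|=O(n^{-1})$;*

*(b) $\Pr(R_n\le c_1^*)=1-\alpha+O(n^{-1})$;*

*(c) $\Pr(|R_n|\le c_2^*)=1-\alpha+O(n^{-2})$.*

With normal critical values, Theorem 4.1 gives errors $O(n^{-1/2})$ in (b) and $O(n^{-1})$ in (c). The proof of Theorem 5.1, in Appendix A.5, uses the uniformity of Theorem 4.1 twice: for the bootstrap model, and for a perturbed root that absorbs the randomness of the critical value.

## 6 Concluding Remarks

For polynomial moments of stable linear processes, interactions at long lags can replace Cramér's condition at every order. The residual bootstrap then attains its classical accuracy whether or not the shocks are smooth.

Our results have three limitations. They do not cover statistics with finite range, which include the sample mean. We have not minimized the number of moments $r$, which exceeds what is needed under Cramér's condition. Finally, Lemma B.1 uses the linearity of (1), so nonlinear models such as GARCH require a further argument.

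## Appendix A: Proofs of the Main Results

Throughout, $\varepsilon=n^{-1/2}$, $\eta=1/12$, $m=\lceil\log^2n\rceil$ and $M=2m+1$. We may assume that $n$ is large. Constants $c,C$ depend only on the constants in the assumptions, the dimensions and fixed exponents. A quantity is *negligible* if, for any prescribed $L$, it is uniformly $O(n^{-L})$ once $r$ is large enough.

Put $Y_t=X_t$ for $t\le m$, and $Y_t=\sum_{i=0}^{m-1}A^iBu_{t-i}$ for $t>m$. In the second case $X_t-Y_t=A^mX_{t-m}$, so Hölder's inequality gives
$$\|g(X_t)-g(Y_t)\|_{L^p}\le C\varrho^m\qquad(1\le p\le r/D).\tag{A.1}$$

Let $\chi$ be a smooth function equal to one on the unit ball of $\mathbf R^q$ and zero outside the ball of radius two. Define
$$\bar T_n=\ell^\top S_n+h_n(S_n),\qquad h_n(x)=\chi(n^{-\eta}x)\big[\varepsilon^{-1}\{H(\mu+\varepsilon x)-H(\mu)\}-\ell^\top x\big].$$
By Lemma B.4, $S_n$ has bounded moments of any prescribed order when $r$ is large. Hence $\Pr(|S_n|>n^\eta)$ and $\Pr(\bar T_n\ne T_n)$ are negligible. Also $E|\bar T_n|\le C$, because $|h_n(x)|\le C\varepsilon|x|^2$.

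### A.1 Proof of Proposition 3.1

By (A.1), replacing $X_t$ by $Y_t$ changes the expectation by at most $Cn|a|\varrho^m$. For $1\le j<m$, let $W$ be defined like $W_j(a)$, with $\sum_{i=0}^{m-1}A^iBu_{t-i}$ in place of $Z_t$. It is a polynomial of degree at most $D$ in the $M$ independent vectors $\tilde u_0$, $\tilde u_{-j}$ and $u_s$, $|s|<m$.

**Step 1: Symmetrization.** Put $t_l=3ml$ for $1\le l\le\lfloor n/(3m)\rfloor-1$. Let $\mathcal F$ be generated by $X_0$ and all shocks except those dated $t_l-j$ and $t_l$. Up to an $\mathcal F$-measurable term, $\sum_ta^\top g(Y_t)$ equals $\sum_lf_l$, where
$$f_l=\sum_{t=t_l-j}^{t_l+m-1}a^\top g(Y_t).$$
The variable $f_l$ depends only on shocks dated in $(t_l-2m,t_l+m)$, and these intervals are disjoint. Therefore
$$\big|Ee^{i\sum_ta^\top g(Y_t)}\big|\le\prod_lE\big|E[e^{if_l}\mid\mathcal F]\big|.$$
For independent $\xi,\zeta$ with independent copies $\tilde\xi,\tilde\zeta$, two applications of the Cauchy–Schwarz inequality give
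$$|Ee^{if(\xi,\zeta)}|^4\le E\cos\{f(\xi,\zeta)-f(\tilde\xi,\zeta)-f(\xi,\tilde\zeta)+f(\tilde\xi,\tilde\zeta)\}.$$
We apply this conditionally on $\mathcal F$ and use Jensen's inequality. Each factor in the product is then at most $(E\cos W)^{1/4}\le\exp\{-E(1-\cos W)/4\}$. It remains to find $j<m$ such that
$$E(1-\cos W)\ge c\delta,\qquad\delta=\min\{c_1^2|a|^2/(8N),\,m^{-3D-1}\}.\tag{A.2}$$
Note that $|a|^2/\delta$ is at most a fixed power of $n$, whereas $\varrho^m$ and $e^{-m}$ are smaller than every power of $n^{-1}$.

**Step 2: Choice of the lag.** Take $\mathcal U$ and $Q$ from Lemma B.3, and use a superscript $Q$ for quantities computed with shocks drawn from $Q$. The moments of $Q$ of order $4D$ are bounded. By the Cauchy–Schwarz inequality, its moments up to order $2D$ are within $Cm^{-1/2}$ of those of $P$. Lemma B.1(c) thus gives $\nu^Q(a)\ge c_1|a|/2$.

Let $w_i=(v_i^Q(a),\dots,v_{i+N-1}^Q(a))^\top$. Then $|w_1|\le C|a|^2$ and $|w_{N+1}|\ge c_1^2|a|^2/(4N)>\delta$. Lemma B.1(b) and Lemma B.2, applied to $w_1/|a|^2$, give $|w_{i+1}|\ge\gamma|w_i|$ for all $i\ge N+1$.

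Since $w_i\to0$, there is a first index $i>N+1$ with $|w_i|\le\delta$, and at this index $|w_i|\ge\gamma\delta$. Hence some $j$ satisfies
$$\gamma\delta/\sqrt N\le v_j^Q(a)\le\delta.$$
Lemma B.1(a) forces $j\le C\log n<m$.

As in (A.1), and by the termwise bound in the proof of Lemma B.1(a), we have $\|W-W_j(a)\|_{L^4(Q)}\le C|a|m\varrho^m=o(\sqrt\delta)$. It follows that
$$c\delta\le E_QW^2\le2\delta,\qquad E_QW^4\le C|a|^4 .$$

**Step 3: Absence of resonance.** By Lemma B.3, on $\mathcal U^M$ we have $W^2\le Cm^{3D}\delta\le1$. Since $1-\cos x\ge x^2/3$ for $|x|\le1$,
$$E(1-\cos W)\ge\tfrac13\int_{\mathcal U^M}W^2\,dP^M .$$
Under $Q^M$, the probability that some coordinate comes from the normal component of $Q$ is at most $2Me^{-m}$. Also $P(\mathcal U)^{-M}\le2$. Therefore
$$c\delta\le E_QW^2\le2\int_{\mathcal U^M}W^2\,dP^M+(2Me^{-m}E_QW^4)^{1/2}.$$
The last term is $o(\delta)$, which proves (A.2). ∎

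### A.2 Proof of Theorem 4.1

Put $t_0=n^{s+1}$.

**Step 1: High frequencies.** We show that $Ee^{it\bar T_n}$ is negligible, uniformly in $n^\eta\le|t|\le t_0$.

By Taylor's theorem and the product rule, all derivatives of $h_n$ of orders $1,\dots,r$ are bounded by $C\varepsilon n^\eta$. The function $e^{ith_n}-1$ vanishes outside the ball of radius $2n^\eta$. Its derivatives of order $j\le r$ are bounded by
$$C(1+|t|\varepsilon n^\eta)^j\le C(2|t|n^{-\eta})^j.$$
Fourier inversion and integration by parts give $e^{ith_n(x)}-1=\int k_t(\xi)e^{i\xi^\top x}d\xi$, where
$$|k_t(\xi)|\le Cn^{q\eta}\big(|t|n^{-\eta}/|\xi|\big)^j\qquad(0\le j\le r).$$
Consequently,
$$Ee^{it\bar T_n}=Ee^{it\ell^\top S_n}+\int k_t(\xi)\,Ee^{i(t\ell+\xi)^\top S_n}\,d\xi .$$

Fix a small $c_2>0$. The integral over $|\xi|>c_2|t|$ is at most $Cn^{q\eta}|t|^qn^{-r\eta}$, which is negligible.

For $|\xi|\le c_2|t|$, put $a=\varepsilon(t\ell+\xi)$. The seminorm $\nu$ satisfies $\nu(\xi)\le C|\xi|$. For small $c_2$ we thus have $\nu(a)\ge c_0\varepsilon|t|/2$ and $c\varepsilon|t|\le|a|\le C\varepsilon|t|$. By Proposition 3.1, $Ee^{i(t\ell+\xi)^\top S_n}$ is smaller than every power of $n^{-1}$, uniformly in these $t$ and $\xi$. This includes $\xi=0$. The integral of $|k_t|$ over this region is at most a fixed power of $n$, so the claim follows.

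**Step 2: Inversion.** Take $R\ge s$ and the polynomials $P_j$ from Lemma B.5 with $L=s+2$. Define $p_j$ by
$$p_j(x)\phi(x/\sigma)=P_j(-d/dx)\Phi(x/\sigma).$$
Because $P_j(0)=0$ and $P_j$ has the parity of $j$, this defines a polynomial with the stated parity. Its coefficients are polynomials in $1/\sigma$ and the coefficients of $P_j$, so they are smooth in $\vartheta$ and uniformly bounded. The Fourier–Stieltjes transform of $\Psi=\Psi_{n,2R}$ is
$$\hat\Psi(t)=e^{-\sigma^2t^2/2}\Big\{1+\sum_{j=1}^{2R}\varepsilon^jP_j(it)\Big\}.$$

Esseen's inequality (Petrov, 1975, Chapter V) applies to any differentiable $\Psi$ of bounded variation with limits $0$ and $1$ at $\mp\infty$. It states that, for an absolute constant $C$,
$$\sup_x|\Pr(\bar T_n\le x)-\Psi(x)|\le C\int_{-t_0}^{t_0}\frac{|Ee^{it\bar T_n}-\hat\Psi(t)|}{|t|}dt+\frac{C\sup|\Psi'|}{t_0}.$$
For $|t|\le1/t_0$ the integrand is bounded, since $E|\bar T_n|\le C$. For $1/t_0\le|t|\le t_0$ the numerator is $O(n^{-s-2})$, by Lemma B.5, Step 1 and the Gaussian decay of $\hat\Psi$. The right side is therefore $O(n^{-s-1})$.

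Finally, $\sup|\Psi_{n,2R}-\Psi_{n,s}|\le C\varepsilon^{s+1}$ and $\Pr(\bar T_n\ne T_n)$ is negligible. ∎

### A.3 Proof of Corollary 4.1

Let $e_t(\theta)$ be the residuals and $\mathcal Q_n(\theta)=(2n)^{-1}\sum_te_t(\theta)^2$. Fix a large integer $R$. The derivatives of $e_t(\theta)$ at $\theta_0$ of orders $0,\dots,R+1$ are stable rational filters of the shocks. They are therefore linear functions of a state (1) with $X_0=0$. The derivatives of $\mathcal Q_n$ at $\theta_0$ up to order $R+1$ are then linear in $\bar g_n$, with $D=2$.

A nonzero linear combination of the first derivatives of $e_t(\theta)$ at $\theta_0$ is a filter $\sum_{j\ge1}b_je_{t-j}$ with
$$\sum_jb_jz^j=z\,\mathsf n(z)/\{\mathsf a(z)\mathsf b(z)\},\qquad\deg\mathsf n<p+p'.$$
Coprimality gives $\mathsf n\ne0$. This function is not a polynomial, so infinitely many $b_j$ are nonzero. In particular, at $\bar g_n=\mu$ the gradient of $\mathcal Q_n$ at $\theta_0$ is zero and its Hessian is positive definite. By the implicit function theorem, the Taylor polynomial of degree $R$ of $\nabla\mathcal Q_n$ has a root $\theta(\bar g_n)$ that is smooth near $\mu$, with $\theta(\mu)=\theta_0$.

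On a small ball around $\theta_0$, all the filters have uniformly summable coefficients. Each derivative of $\mathcal Q_n$ is thus bounded there by $Cn^{-1}\sum_te_t^2$. On the event $|S_n|\le n^\eta$, the function $\mathcal Q_n$ is therefore uniformly strongly convex on a small fixed ball, and
$$|\hat\theta-\theta(\bar g_n)|\le C|\nabla\mathcal Q_n(\theta(\bar g_n))|\le Cn^{-(R+1)/4}.$$

The function $H=\lambda^\top\theta(\cdot)$ has influence function $e_t\sum_jb_je_{t-j}$ with a filter as above. It has positive variance and infinite range, so Theorem 4.1 applies. Since $\Psi_{n,s}$ has a bounded derivative, taking $R$ large completes the proof. ∎

### A.4 Proof of Proposition 4.1

Let $H_2$ be the quadratic term of the Taylor expansion of $H$ at $\mu$, and put $\tau_n=2\pi\sqrt n/h$. By the lattice hypothesis, $e^{i\tau_n\ell^\top S_n}$ is nonrandom. Moreover,
$$\tau_n(T_n-\ell^\top S_n)=2\pi H_2(S_n)/h+o_p(1).$$
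By Lemma B.4 and the method of moments, $S_n$ converges in distribution to $\zeta\sim\mathcal N(0,\Sigma)$.

The characteristic function of a Gaussian quadratic form has no zeros. Hence there is a smooth, compactly supported $w$ with $E[w(\ell^\top\zeta)e^{2\pi iH_2(\zeta)/h}]\ne0$. It follows that $|E[w(T_n)e^{i\tau_nT_n}]|$ has a positive limit.

In contrast, $\int w(x)e^{i\tau_nx}d\Psi_{n,1}(x)\to0$ by the Riemann–Lebesgue lemma. Integration by parts bounds the difference between these two integrals by $C\tau_n\sup_x|\Pr(T_n\le x)-\Psi_{n,1}(x)|$, and the result follows. ∎

### A.5 Proof of Theorem 5.1

**Step 1: The original root.** The state $X_t=(y_t^\top,x_{t-1}^\top)^\top$ obeys (1) with $u_t=c+e_t$. With $D=4$, we have $\hat\theta=\theta(\bar g_n)$ and $\hat\tau=\tau(\bar g_n)$ for functions that are smooth near $\mu$. At the stationary moments of any nearby VAR model, these functions return that model's $\theta$ and $\tau$. Here $\tau^2\ge\operatorname{tr}(\Omega\Lambda\Gamma\Lambda^\top)>0$, because the part of (3) involving $\Lambda$ is uncorrelated with the rest.

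Thus $R_n=T_n$ for $H(z)=\{\theta(z)-\theta\}/\tau(z)$, and $\sigma=1$. With $J=(I_k,0,\dots,0)^\top$, equation (3) gives
$$W_j(\ell)=(e_0-\tilde e_0)^\top\Lambda F^{j-1}J(e_{-j}-\tilde e_{-j})/\tau .$$
Suppose that $v_j(\ell)=0$ for all large $j$. Since $\Omega$ and $(J,FJ,\dots,F^{p-1}J)$ are nonsingular, $\Lambda F^j=0$ for some $j$. Then $\Lambda F^{kp}=0$, contrary to Assumption 5.1. So $R_n$ has infinite range, and Theorem 4.1 applies with $s=3$. We take the corresponding $r$ to be even and at least $8$.

**Step 2: The bootstrap root.** Let $\bar g_n^+$ be the sample mean of all monomials of degree at most $r$ in $X_t$, and let $\mu^+$ be its stationary expectation. The residuals have mean zero and variance $\hat\Omega$. The bootstrap model is therefore a VAR model whose parameter is $\hat\theta$, and its root has $\sigma=1$.

Its vector $\vartheta$ is a smooth function of $\bar g_n^+$ that equals the true vector at $\mu^+$. By continuity and Lemma B.1(c), it satisfies Assumptions 3.1 and 4.1 with fixed constants on the event $\mathcal E_n=\{|\bar g_n^+-\mu^+|\le c\}$, for small $c$. Lemma B.4 gives $\Pr(\mathcal E_n^c)=O(\varepsilon^4)$ and $E|\bar g_n^+-\mu^+|=O(\varepsilon)$.

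By Theorem 4.1, on $\mathcal E_n$,
$$\Pr{}^*(R_n^*\le x)=\Phi(x)+\sum_{j=1}^3\varepsilon^jp_j(x;\bar g_n^+)\phi(x)+O(\varepsilon^4),\tag{A.3}$$
with a nonrandom bound on the remainder. The coefficients of $p_j(\cdot\,;z)$ are smooth in $z$. The same formula with $\mu^+$ in place of $\bar g_n^+$ holds for $\Pr(R_n\le x)$. Subtracting the two proves (a).

**Step 3: A perturbed root.** Let $h$ be smooth near $\mu^+$, with $h(\mu^+)=0$. We apply Theorem 4.1 to the true model, with the enlarged list of monomials and the functions $H+\delta h$. The influence function at $\delta=0$ is unchanged and has infinite range. The assumptions therefore hold uniformly for small $|\delta|$.

Let $\dot\sigma$ be the derivative at zero of the asymptotic standard deviation with respect to $\delta$. Smoothness in $\vartheta$ gives, uniformly in $x$,
$$\Pr\{R_n+\delta\varepsilon^{-1}h(\bar g_n^+)\le x\}=\Pr(R_n\le x)-\delta\dot\sigma x\phi(x)+O(\delta^2+\varepsilon|\delta|+\varepsilon^4).\tag{A.4}$$
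All these distribution functions are within $O(\varepsilon^4)$ of functions with bounded derivatives. Hence shifting $x$ by $O(\varepsilon^j)$, $j\le4$, changes them by $O(\varepsilon^j)$, and strict inequalities may replace weak ones.

**Step 4: Coverage.** For (b), let $z=\Phi^{-1}(1-\alpha)$. Inverting (A.3) gives $c_1^*=z-\varepsilon p_1(z;\bar g_n^+)+O(\varepsilon^2)$ on $\mathcal E_n$. Put $b=z-\varepsilon p_1(z;\mu^+)$ and $h=p_1(z;\cdot)-p_1(z;\mu^+)$. Then (A.4) with $\delta=\varepsilon^2$ yields
$$\Pr(R_n\le c_1^*)=\Pr(R_n\le b)+O(\varepsilon^2)=1-\alpha+O(\varepsilon^2).$$

For (c), let $z=\Phi^{-1}(1-\alpha/2)$. By parity, for $x\ge0$ and on $\mathcal E_n$,
$$\Pr{}^*(|R_n^*|\le x)=2\Phi(x)-1+2\varepsilon^2p_2(x;\bar g_n^+)\phi(x)+O(\varepsilon^4),$$
and the same holds for $R_n$ with $\mu^+$. Put $b=z-\varepsilon^2p_2(z;\mu^+)$ and $h=p_2(z;\cdot)-p_2(z;\mu^+)$. Then $\Pr(|R_n|\le b)=1-\alpha+O(\varepsilon^4)$, and $c_2^*=b-\varepsilon^2h(\bar g_n^+)+O(\varepsilon^4)$ on $\mathcal E_n$.

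Using (A.4) first with $\delta=\varepsilon^3$ and then with $\delta=-\varepsilon^3$, we obtain
$$\Pr(R_n\le c_2^*)=\Pr(R_n\le b)-\varepsilon^3\dot\sigma b\phi(b)+O(\varepsilon^4),$$
$$\Pr(R_n<-c_2^*)=\Pr(R_n<-b)-\varepsilon^3\dot\sigma b\phi(b)+O(\varepsilon^4).$$
The terms of order $\varepsilon^3$ cancel in the difference, which proves (c). ∎

## Appendix B: Auxiliary Results

### B.1 Interactions at Long Lags

**Lemma B.1.** *Suppose Assumption 3.1 holds with $r\ge4D$.*

*(a) $\|W_j(a)\|_{L^4}\le C|a|\varrho^j$.*

*(b) The vectors $w_j=(v_j(a),\dots,v_{j+N-1}(a))^\top$ satisfy $w_{j+1}=\mathbf Cw_j$ for $j\ge1$, where $\mathbf C$ depends only on $A$ and $\|\mathbf C\|\le C$. Moreover, $v_j(a)>0$ for infinitely many $j$ if and only if $\nu(a)>0$.*

*(c) For fixed $j$, $v_j(a)$ is a quadratic form in $a$. Its coefficients are polynomials in the moments of $P$ up to order $2D$, and depend continuously on $(A,B)$.*

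*Proof.* The term of index $t$ in $W_j(a)$ is a mixed second difference of a polynomial, with increments $A^tB(\tilde u_0-u_0)$ and $A^{t+j}B(\tilde u_{-j}-u_{-j})$. By Hölder's inequality, its $L^4$ norm is at most $C|a|\varrho^{2t+j}$. Summing over $t$ gives (a).

Let $U=\sum_{i\ge1}A^iBu_{-i}$, and let $U^{(j)}$ be $U$ with $u_{-j}$ replaced by $\tilde u_{-j}$. Then $W_j(a)=V(U)-V(U^{(j)})$, where
$$V(x)=\sum_{t\ge0}\Delta_0\,a^\top g\Big(A^tx+\sum_{i=0}^tA^{t-i}Bu_i\Big).$$
This is a polynomial in $x$ of degree at most $D$. Its random coefficients do not depend on $j$ and are independent of $(U,U^{(j)})$. Thus $v_j(a)$ is a linear combination, with weights not depending on $j$, of the moments of $(U,U^{(j)})$ up to order $2D$.

Let $\kappa_i$ be the cumulant tensor of order $i$ of $u_1$. Consider a joint cumulant of order $i$ of coordinates of $U$ and $U^{(j)}$. If all the coordinates come from the same vector, it equals the corresponding cumulant of $U$. Otherwise it equals that cumulant minus an entry of $(A^jB)^{\otimes i}\kappa_i$. Expressing moments through cumulants shows that $v_j(a)$ is a fixed polynomial of degree at most $2D$ in the entries of $A^j$. It also gives (c), since all the series involved converge geometrically.

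The $N$ monomials of degree at most $2D$ in the entries of $A^{j+1}$ are obtained from those of $A^j$ by a fixed matrix, whose entries are polynomials in $A$. By the Cayley–Hamilton theorem, $v_j(a)$ satisfies a monic linear recurrence of order $N$ with bounded coefficients. Let $\mathbf C$ be its companion matrix. The last claim in (b) holds because $\ker\mathbf C^j=\ker\mathbf C^N$ for $j\ge N$. ∎

**Lemma B.2.** *For every $N$ and $\kappa\ge1$ there is $\gamma>0$ with the following property. If $\mathbf C$ is an $N\times N$ matrix with $\|\mathbf C\|\le\kappa$, and if $|w|\le\kappa$ and $|\mathbf C^Nw|\ge1/\kappa$, then $|\mathbf C^{j+1}w|\ge\gamma|\mathbf C^jw|$ for all $j\ge N$.*

*Proof.* By compactness, it suffices to treat $\mathbf C$ in a neighborhood of a given $\mathbf C_0$. Take a circle around zero that has all nonzero eigenvalues of $\mathbf C_0$ outside it. Let $\Pi$ be the spectral projection of $\mathbf C$ for the inside of this circle. It is continuous in $\mathbf C$ and commutes with $\mathbf C$.

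At $\mathbf C_0$, the matrix $\mathbf C(I-\Pi)+\Pi$ is invertible and $(\mathbf C\Pi)^N=0$. So there are $0<\gamma_0\le1\le\kappa_1$ such that, on a neighborhood, $|\mathbf Cx|\ge\gamma_0|x|$ whenever $\Pi x=0$, and $\|\mathbf C\Pi\|\le\kappa_1$. After shrinking the neighborhood, also $\|(\mathbf C\Pi)^N\|\le\gamma_0^N/(4\kappa^2\kappa_1^N)$.

For $j\ge N$, write $\mathbf C^jw=x_j+y_j$ with $x_j=\mathbf C^j(I-\Pi)w$ and $y_j=(\mathbf C\Pi)^jw$. Then $|y_j|\le\gamma_0^{N\lfloor j/N\rfloor}/(4\kappa)$. Hence $|x_N|\ge1/(2\kappa)$, and
$$|x_j|\ge\gamma_0^{j-N}/(2\kappa)\ge2|y_j|.$$
It follows that $|\mathbf C^{j+1}w|\ge|x_{j+1}|/2\ge\gamma_0|x_j|/2\ge\gamma_0|\mathbf C^jw|/3$. ∎

**Lemma B.3.** *Suppose Assumption 3.1 holds with $r\ge2D$, and let $\mathcal N$ be the standard normal distribution on $\mathbf R^k$. There is a Borel set $\mathcal U$ with $P(\mathcal U)\ge1-1/(2M)$ such that, for*
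$$Q=\frac{P(\,\cdot\cap\mathcal U)+e^{-m}\mathcal N}{P(\mathcal U)+e^{-m}},$$
*every polynomial $f$ of degree at most $D$ on $(\mathbf R^k)^M$ satisfies $\sup_{\mathcal U^M}f^2\le Cm^{3D}\int f^2\,dQ^M$.*

*Proof.* Let $\varphi(u)$ list the monomials of degree at most $D$ on $\mathbf R^k$, including the constant. For $\beta>0$, start from $\mathcal U_0=\mathbf R^k$ and define
$$\Gamma_i=\int_{\mathcal U_i}\varphi\varphi^\top dP+e^{-m}\int\varphi\varphi^\top d\mathcal N,\qquad\mathcal U_{i+1}=\{u\in\mathcal U_i:\varphi(u)^\top\Gamma_i^{-1}\varphi(u)\le\beta\}.$$
By concavity of the log determinant,
$$\log\det\Gamma_i-\log\det\Gamma_{i+1}\ge\operatorname{tr}\{\Gamma_i^{-1}(\Gamma_i-\Gamma_{i+1})\}\ge\beta P(\mathcal U_i\setminus\mathcal U_{i+1}).$$
Since $ce^{-m}I\preceq\Gamma_i\preceq CI$, the left sides sum to at most $C_1m$. Choose $\beta=2C_1mM$ and $\mathcal U=\bigcap_i\mathcal U_i$. Then $P(\mathcal U^c)\le1/(2M)$.

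Letting $i\to\infty$ shows that $\varphi^\top(\int\varphi\varphi^\top dQ)^{-1}\varphi\le2\beta$ on $\mathcal U$. Equivalently, an $L^2(Q)$-orthonormal basis $\varphi_0=1,\varphi_1,\dots$ of the polynomials of degree at most $D$ satisfies $\sum_i\varphi_i^2\le2\beta$ on $\mathcal U$.

Expand $f$ in the product basis. Only products with at most $D$ nonconstant factors occur, and on $\mathcal U^M$ their squares sum to at most
$$\sum_{i\le D}\binom Mi(2\beta)^i\le Cm^{3D}.$$
The Cauchy–Schwarz inequality completes the proof. ∎

### B.2 Low Frequencies

**Lemma B.4.** *Suppose Assumption 3.1 holds. For each multi-index $\alpha$ with $1\le|\alpha|\le r/D$, the corresponding cumulant of $S_n$ is*
$$\varepsilon^{|\alpha|-2}\lambda_\alpha+\varepsilon^{|\alpha|}\omega_\alpha+O(\varrho^{n/2}).$$
*Here $\lambda_\alpha=0$ if $|\alpha|=1$. The quantities $\lambda_\alpha$ and $\omega_\alpha$ are uniformly bounded, and are real analytic functions of $A$, $B$ and the moments of $u_1$ and $X_0$.*

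*Proof.* The joint cumulant tensor of $Z_{t_1},\dots,Z_{t_l}$ is
$$\sum_{s\le\min t}(A^{t_1-s}B\otimes\dots\otimes A^{t_l-s}B)\kappa_l,$$
which is $O(\varrho^{\max t-\min t})$. For $X_{t_1},\dots,X_{t_l}$, the terms with $s\le0$ are replaced by $A^{t_1}\otimes\dots\otimes A^{t_l}$ applied to the cumulant of $X_0$. This changes the value by $O(\varrho^{\max t})$.

We use the product formula for cumulants (Brillinger, 1975, Theorem 2.3.2). It writes a joint cumulant of monomials as a sum over those partitions of their factors that connect all the monomials. Each partition contributes the product of the cumulants of its blocks. The time intervals spanned by the blocks of such a partition cover $[\min t,\max t]$.

Hence the joint cumulant $K(t)$ of given coordinates of $g(Z_{t_1})-\mu,\dots,g(Z_{t_i})-\mu$, with $i=|\alpha|$, is $O(\varrho^{\max t-\min t})$. Changing one block at a time shows that its analogue for $X$ is $K(t)+K_1(t)$, where $K_1(t)=O(\varrho^{\max t})$.

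Since $K$ is shift invariant, the sum of $K+K_1$ over $\{1,\dots,n\}^i$ equals $n\lambda_\alpha+\omega_\alpha+O(\varrho^{n/2})$, where
$$\lambda_\alpha=\sum_{t\in\mathbf Z^i:\,\min t=0}K(t),\qquad\omega_\alpha=\sum_{t\in\{1,2,\dots\}^i}K_1(t)-\sum_{t\in\mathbf Z^i:\,\min t=0}(\max t)K(t).$$
The same geometric bounds hold locally uniformly for complex parameter values with $A$ stable. This gives analyticity. ∎

**Lemma B.5.** *Suppose Assumptions 3.1 and 4.1 hold, and fix $L$. For any $R\ge4(L+1)$, and $r$ large enough,*
$$Ee^{it\bar T_n}=e^{-\sigma^2t^2/2}\Big\{1+\sum_{j=1}^{2R}\varepsilon^jP_j(it)\Big\}+O(n^{-L})$$
*uniformly in $|t|\le n^\eta$. The $P_j$ are real polynomials with $P_j(0)=0$ and $P_j(-y)=(-1)^jP_j(y)$. Their coefficients are polynomials in the $\lambda_\alpha$, the $\omega_\alpha$ and the derivatives of $H$ at $\mu$. For $j\le R$, $P_j$ does not depend on $R$.*

*Proof.* **Step 1: A region without zeros.** Put
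$$\xi_t=(g(Y_t)-\mu)1\{|g(Y_t)-\mu|\le n^\eta\},\qquad S^\circ=\varepsilon\sum_{t=1}^n\xi_t.$$
By (A.1) and Markov's inequality, $\|S^\circ-S_n\|_{L^p}$ is negligible for each fixed $p$. So are the differences between cumulants of any fixed order.

Let $z\in\mathbf C^q$ satisfy $|z|_\infty\le cn^{1/2-\eta}/m$. Split $z^\top S^\circ$ into sums $\zeta_1,\zeta_2,\dots$ over consecutive blocks of $m$ dates, the last possibly shorter. These sums are one-dependent. For small $c$, the variables $w_l=e^{\zeta_l}-1$ satisfy $|w_l|\le1/8$.

Put $f_l=Ee^{\zeta_1+\dots+\zeta_l}$ and $f_0=f_{-1}=1$. Expanding the last factors one at a time gives
$$f_l-f_{l-1}=\sum_{i=1}^lE[w_l\cdots w_{l-i+1}]\,f_{l-i-1}.$$
By induction, $|f_l/f_{l-1}-1|\le\sum_{i\ge1}8^{-i}2^i<1/2$. Therefore $\log Ee^{z^\top S^\circ}$ is analytic on this polydisk and is bounded there by $n$.

**Step 2: Expansion of the transform.** Let $|z|_\infty\le Cn^\eta$. By Cauchy's estimates, the Taylor terms of degree greater than $R+2$ sum to $O(n^{1-R/4})$. Lemma B.4 then gives
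$$\log Ee^{z^\top S^\circ}=\tfrac12z^\top\Sigma z+\sum_{j=1}^R\varepsilon^j\pi_j(z)+O(n^{1-R/4}),$$
where
$$\pi_j(z)=\sum_{|\alpha|=j+2}\frac{\lambda_\alpha z^\alpha}{\alpha!}+\sum_{|\alpha|=j}\frac{\omega_\alpha z^\alpha}{\alpha!},\qquad|\varepsilon^j\pi_j(z)|\le Cn^{-j/4}.$$
Let $\Pi_j(z)$ be the coefficient of $\varepsilon^j$ in $\exp\{\sum_i\varepsilon^i\pi_i(z)\}$.

If $z=it\ell+w$ with $|t|\le n^\eta$ and $|w|_\infty\le1$, then $\operatorname{Re}(z^\top\Sigma z)\le-\sigma^2t^2+C|t|+C\le C$. On this set,
$$Ee^{z^\top S^\circ}=e^{z^\top\Sigma z/2}\sum_{j=0}^R\varepsilon^j\Pi_j(z)+O(n^{-L}).$$
We apply Cauchy's estimates in $w$ and then replace $S^\circ$ by $S_n$. For each fixed $\alpha$, this yields
$$E[S_n^\alpha e^{it\ell^\top S_n}]=\sum_{j=0}^R\varepsilon^j\,\partial_z^\alpha\big[\Pi_j(z)e^{z^\top\Sigma z/2}\big]_{z=it\ell}+O(n^{-L}).\tag{B.1}$$

**Step 3: The nonlinear terms.** Let $H_j$ be the homogeneous term of degree $j$ in the Taylor expansion of $H$ at $\mu$. Let $G_j(y,x)$ be the coefficient of $\varepsilon^j$ in $\exp\{y\sum_{i=1}^R\varepsilon^iH_{i+1}(x)\}$.

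On the event $|S_n|\le n^\eta$, we have $|t\varepsilon^iH_{i+1}(S_n)|\le Cn^{-i/4}$. Taylor's theorem then gives
$$e^{ith_n(S_n)}=\sum_{j=0}^R\varepsilon^jG_j(it,S_n)+O(n^{-L}).$$
The polynomial $\varepsilon^jG_j(it,\cdot)$ has bounded coefficients, because $G_j$ has degree at most $j$ in $y$. By the Cauchy–Schwarz inequality, the complementary event contributes a negligible amount to the expectations.

Multiplying by $e^{it\ell^\top S_n}$ and using (B.1) proves the expansion, with
$$P_j(y)=\sum_{\substack{j_1+j_2=j\\0\le j_1,j_2\le R}}e^{-z^\top\Sigma z/2}\,G_{j_1}(y,\partial_z)\big[\Pi_{j_2}(z)e^{z^\top\Sigma z/2}\big]\Big|_{z=y\ell}.$$
The parity of $P_j$ follows from $G_j(-y,-x)=(-1)^jG_j(y,x)$ and $\Pi_j(-z)=(-1)^j\Pi_j(z)$. Finally, $P_j(0)=0$ because $G_j(0,\cdot)=0$ and $\Pi_j(0)=0$ for $j\ge1$. ∎
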